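\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\newtheorem*{TAP}{Theorem A$'$}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title{Existence of foliations of depth one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed manifold of dimension $n\ge 4$, every co-oriented hyperplane
field is homotopic to a smooth foliation of depth one: the complement of
the compact leaves fibers over the circle. There are at most $3n+8$
compact leaves. All these foliations are induced from a single foliation
of a closed $4$-manifold. The proof is by handle theory and does not use
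Thurston's existence theorem.
\end{abstract}
\maketitle

\section{Introduction}

After the fibrations, the simplest foliations of codimension one are those
built like Reeb's foliation of $S^3$. We say that a co-oriented foliation
of codimension one on a compact manifold has \emph{depth one} if its
compact leaves form a nonempty finite set, and if the other leaves are the
components of the fibers of a locally trivial fibration of the complement
over the circle. Every noncompact leaf is then proper, has no holonomy, and
accumulates only on compact leaves. These foliations belong to the
classical family of foliations \emph{almost without holonomy}, whose
structure is well understood \cite{MMT,CC}. This paper determines which
manifolds carry one.

The first existence theorems for foliations produced examples of this kind,
by spinning the pages of open books. They cover the closed $3$-manifolds
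\cite{Li,Wo}, the odd-dimensional spheres \cite{La,Du,Ta}, and some families
of simply connected manifolds of odd dimension \cite{AC,DL}. The general
existence problem was then solved by a different method.

\begin{thm}[Thurston \cite{Th76}]
Every hyperplane field on a closed manifold is homotopic to the tangent
field of a smooth foliation.
\end{thm}

This gives no control of the depth. Thurston's construction, like the later
one of Meigniez \cite{Me}, who obtains dense leaves, fills unfoliated holes
by means of commutators of diffeomorphisms. By H\"older's theorem, the
suspension of a nonabelian group of increasing diffeomorphisms of an
interval always has a noncompact leaf with holonomy. On the other hand, a
manifold with nonzero signature has no open book at all \cite{Qu}. As far
as we know, it has remained undecided in every dimension $n\ge4$ whether the
Euler characteristic is the only obstruction to a foliation of depth one,
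or even to a foliation almost without holonomy. We prove that it is.

\begin{TA}
On a closed connected manifold of dimension $n\ge4$, every co-oriented
hyperplane field is homotopic to a $C^\infty$ foliation of depth one with
at most $3n+8$ compact leaves.
\end{TA}

\begin{cor}
Every closed connected manifold of dimension $n\ge4$ with zero Euler
characteristic contains a closed hypersurface, with at most $3n+8$
components, whose complement fibers over the circle.
\end{cor}

This applies, for instance, to all closed hyperbolic manifolds of odd
dimension at least $5$, and to the connected sum of a $K3$ surface with
twelve copies of $S^1\times S^3$. The noncompact leaves that we obtain
have linear growth.

The foliations of Theorem A all come from one example.

\begin{TB}
There is a closed $4$-manifold $U$, with a smooth foliation $\U$ of depth
one having a single compact leaf, with the following property. For every
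closed connected manifold $M$ of dimension at least $4$ and every
co-oriented hyperplane field on $M$, there is a map $F:M\to U$ transverse
to $\U$ such that $F^*\U$ is homotopic to the given field.
\end{TB}

For open manifolds, maps transverse to a foliation are provided by the
Gromov--Phillips theorem \cite{Ph}. That theorem says nothing about closed
ones.

\medbreak
The proof runs as follows. A manifold with zero Euler characteristic can be
built from round handles, as Asimov showed \cite{As}. The cobordism defined
by some round handles has a foliation of depth one, tangent to its
boundary, as soon as it carries a cohomology class that is nonzero on their
core circles. We call it a \emph{layer} in that case. The difficulty is
that Asimov's core circles are contractible in their cobordisms.

We create the missing class as a linking number, by drilling out a
submanifold $S^1\times D^{n-3}$ before the round handle is attached, and
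putting it back afterwards. The drilling and the refilling are round
handles too. They are layers if the factor $S^1$ follows a loop that is
already homologically essential. This requires the attaching torus of the
given round handle to have a \emph{neck}, that is, a cross-section cut out
by disks.

To get necks, we never pair two handles of the manifold with each other.
Each of them is paired with a new trivial handle. The trivial handles
borrowed in this way are unlinked from everything else, and the vanishing
of the Euler characteristic allows us to give them back at the end.

Section \ref{build} contains this construction. Section \ref{homotopy}
adjusts the homotopy class and completes the proof of Theorem A. Section
\ref{universal} proves Theorem B, and Section \ref{boundary} extends
Theorem A to manifolds with boundary.

\subsection{Terminology and notation.}\label{notation}

Everything is smooth, $n\ge4$, and corners are rounded without mention.
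Cohomology has integer coefficients. The circle is $S^1=\R/\Z$, with
coordinate $\theta$. Co-oriented hyperplane fields are represented by
nonsingular $1$-forms.

A \emph{cobordism} is a compact $n$-manifold $W$ with a splitting
$\partial W=\partial_-W\sqcup\partial_+W$. It is a \emph{stack} of the
cobordisms $B_0,\dots,B_r$ if it is obtained by gluing each $\partial_+B_i$
to $\partial_-B_{i+1}$.

A handle of index $j$, with $1\le j\le n-2$, is \emph{trivial} if it is
attached in a chart $(x,y)\in\R^j\times\R^{n-1-j}$ along the sphere
$\{|x|=2,\ y=0\}$, framed by $(|x|-2,y)$, and if all other handles are
attached away from it and from this chart. Its effect is a boundary
connected sum with $S^j\times D^{n-j}$.

A \emph{round handle} of index $j$ is $S^1\times D^j\times D^{n-1-j}$,
attached along $S^1\times S^{j-1}\times D^{n-1-j}$. Its \emph{core} is
$S^1\times0\times0$, and its \emph{attaching torus} is
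$S^1\times S^{j-1}\times0$. In Section \ref{homotopy} we also use
\emph{twisted} round handles, in which the product with $S^1$ is replaced
by the mapping torus of a reflection of $D^{n-1-j}$.

A cobordism $B$ is \emph{elementary} if it is obtained from $L\times[0,1]$
by attaching finitely many disjoint round handles to $L\times1$. Here $L$
is closed, and may be empty or disconnected. Turned upside down, $B$ is
still elementary, with the same cores.

We use the standard model of $B$ (\cite[\S3]{Mi}, with an extra circle
factor). It comes with a function $\phi:B\to[0,1]$ and a vector field
$\nabla$, such that $\partial_-B=\phi^{-1}(0)$, $\partial_+B=\phi^{-1}(1)$,
and $d\phi(\nabla)>0$ off the cores. Let $T\subset L$ be the union of the
attaching tori. Then $B$ is covered by the following open sets:
\begin{itemize}
\item $(L\setminus T)\times[0,1]$, where $\phi$ is the second projection
and $\nabla$ is vertical;
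\item for each core, a $\nabla$-invariant neighborhood, which meets $L$ in
the attaching region. It has coordinates $(\theta,x,y)$ in which
$\phi=\frac12-|x|^2+|y|^2$ and $d\theta(\nabla)=0$.
\end{itemize}
In a stack, the collars are chosen so that the fields $\nabla$ fit together
smoothly, and so do the functions $i+\phi_i$ on the $B_i$. The resulting
function is called $\Phi$.

\section{Building a foliation of depth one.}\label{build}

\begin{dfn}
A \emph{layer} is an elementary cobordism $B$, together with a class
$\xi\in H^1(B)$ that is nonzero on every core and on every connected
component of $B$.
\end{dfn}

For example, $S^1\times D^{n-1}$ is a layer, with one round handle of index
$0$ or $n-1$. We first foliate stacks of layers. We then give a criterion
for an elementary cobordism to be such a stack. Finally we cut the given
manifold into cobordisms satisfying the criterion.

\subsection{First step: foliating the layers.}

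Fix a smooth function $b:[0,1]\to\R$ that is positive on $(0,1)$ and
vanishes to infinite order at $0$ and $1$. We pull back a spiral foliation
of the annulus by a map whose critical circles are transverse to the
spirals. The same device appears in the filling of holes in
\cite[\S2.3]{Me}.

\begin{pro}\label{foliate}
A stack of layers $B_0,\dots,B_r$ has a foliation of depth one whose
compact leaves are the components of the $\partial B_i$.
\end{pro}

\begin{proof}
Consider one layer $(B,\xi)$, with $\partial_-B=L$. If $k\ne0$ is the value
of $\xi$ on a core, then $\xi$ restricts to the class of $k\,d\theta$ on the
corresponding attaching region. So $\xi|_L$ is represented by a map
$L\to S^1$ equal to $k\theta$ on each attaching region. Extend it to a map
$u:B\to S^1$ that is constant along $\nabla$ and equals $k\theta$ on the
model neighborhood of each core. The map $u$ is not null-homotopic on any
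component of $B$. Put
\begin{equation}\label{form}
\omega=d\phi+b(\phi)\,du .
\end{equation}
Off the cores, $\omega(\nabla)>0$. On a core,
$\omega(\partial_\theta)=k\,b(\frac12)\neq0$. So $\omega$ is nonsingular,
and clearly $\omega\wedge d\omega=0$. Along $\partial B$ it agrees with
$d\phi$ to infinite order. Hence the forms of the successive layers define
a smooth foliation of the stack, for which the components of the
$\partial B_i$ are leaves.

Let $G$ be a primitive of $1/b$ on $(0,1)$. In $\Int B$ we have
$\omega=b(\phi)\,dp$, where
\[
p=u+G(\phi):\Int B\to S^1 .
\]
Choose a vector field $V$ on $B$ with $\omega(V)=1$. The field $b(\phi)V$
vanishes on $\partial B$, so it is complete on $\Int B$, and $dp$ takes the
value $1$ on it. Therefore $p$ is a locally trivial fibration.

Let $C$ be a component of $\Int B$. It is not compact. As $p|_C$ is not
null-homotopic, its fibers have finitely many components, all
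diffeomorphic. If one of them were compact, $C$ would be compact. So there
is no compact leaf in $\Int B$.
\end{proof}

In a collar of $\partial B$, a fiber of $p$ is one half of the infinite
cyclic covering of $\partial B$ defined by $u$. The rest of the fiber is
compact. This shows that the noncompact leaves have linear growth.

\subsection{Second step: making the cores essential.}

Let $W$ be an elementary cobordism with $\partial_-W=L$, whose round
handles are untwisted and have indices between $1$ and $n-3$. The union $T$
of the attaching tori has codimension at least $2$ in $L$.

\begin{dfn}
A \emph{neck} for $W$ is a finite union $N\subset L$ of disjoint embedded
$(n-2)$-disks such that:
\begin{enumerate}
\item $N$ is transverse to $T$, and $\partial N\cap T=\emptyset$;
\item $N$ meets each attaching torus $S^1\times S^{j-1}$ exactly in one
sphere $\{*\}\times S^{j-1}$;
\item each disk meets $T$ in a nonempty connected set.
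\end{enumerate}
We co-orient each disk by the direction of the factor $S^1$.
\end{dfn}

\begin{pro}\label{three}
Assume that $W$ has a neck, and that some class $\mu\in H^1(W)$ is nonzero
on every component of $L$. Then $W$ is a stack of three layers. If $L$ is
connected, so is the upper boundary of each of them.
\end{pro}

The proof extends the neck along a loop. It is a horizontal analogue of the
extension of a hole along a transverse arc in \cite{Th76} and
\cite[\S2.3]{Me}.

\begin{proof}
\emph{A ribbon containing the neck.}
Every path in $L$ with ends off $T\cup N$ can be homotoped off $T\cup N$,
relative to its ends. Indeed, a generic path misses $T$ and crosses $N$
finitely often. Since $T\cap N$ has codimension at least $2$ in $N$, each
crossing point is joined to $\partial N$ by an arc in $N\setminus T$.
Dragging the path along this arc removes the crossing.

In each component of $L$ choose a loop $\gamma$ with $\mu(\gamma)\neq0$.
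Replacing it by its square if necessary, we may assume that it preserves
orientation. By the above, and since $\dim L\ge3$, we may take it embedded
and disjoint from $T\cup N$. Its normal bundle is trivial, so it is the core
of a thin co-oriented hypersurface $S^1\times D^{n-3}$ disjoint from
$T\cup N$.

Join the boundary of each disk of $N$ to the boundary of the hypersurface
lying in the same component of $L$. By the same argument as before, this
can be done by disjoint arcs whose interiors miss $T$, $N$ and these
hypersurfaces. Thicken each arc to a thin co-oriented band
$[0,1]\times D^{n-3}$. Such a band is specified by a unit normal field along
the arc. The normal sphere $S^{n-3}$ is connected, so we can match the given
co-orientations at both ends.

Let $H$ be the union of the hypersurfaces, the disks and the bands. Then:
\begin{itemize}
\item $H$ is co-oriented, and meets each component of $L$ in one copy of
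$S^1\times D^{n-3}$, on whose core $\mu$ is nonzero;
\item $H\cap T=N\cap T$, and $\partial H\cap T=\emptyset$.
\end{itemize}
Shrink the attaching regions so that they miss $\partial H$.

\smallskip
\emph{Three elementary cobordisms.}
Write $W$ as $L\times[0,1]$ with round handles attached on top. Push the
interior of $H\times1$ down into $L\times(0,1)$. This gives a properly
embedded submanifold $\widehat H$ of codimension $2$. Let $R$ be a thin
closed tubular neighborhood of $\widehat H$, disjoint from the attaching
regions. Let $B_1$ be the closure of $(L\times[0,1])\setminus R$.

Near a component of $H$, this situation is the product of $S^1$ with the
following one. From $D^{n-2}\times[0,1]$ one removes a neighborhood of an
unknotted $(n-3)$-disk whose boundary lies in the top face. What remains is
a collar of the bottom face with a $1$-handle attached, and the removed
neighborhood is a $2$-handle cancelling it.

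Hence $B_1$ is elementary, with one round $1$-handle for each component of
$L$, and $R$ consists of round $2$-handles attached to $\partial_+B_1$. The
cores of all these round handles are freely homotopic in $W$ to the loops
$\gamma$.

Now $R$ and the original round handles of $W$ are attached to
$\partial_+B_1$ along disjoint regions. We attach the original ones first,
which gives an elementary cobordism $B_2$. We attach $R$ last, which gives
$B_3$. Thus $W$ is the stack of $B_1,B_2,B_3$.

Each $\partial_+B_i$ is obtained from $L$ by removing a tubular neighborhood
of $\partial H$, of $T$, or of both, and gluing in connected pieces with
nonempty boundary. The removal disconnects no component of $L$, because the
codimensions are at least $2$. This proves the assertion about
connectedness. It also shows that every component of $\partial_+W$ meets
$R$, so every component of $B_3$ contains a core.

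\smallskip
\emph{The classes.}
The restrictions of $\mu$ make $B_1$ and $B_3$ into layers.

While it is pushed down to $\widehat H$, the ribbon $H\times 1$ sweeps out a
co-oriented hypersurface. Its intersection with $B_1$ is properly embedded,
and defines a class $\lambda\in H^1(B_1)$. On loops in
$(L\times1)\setminus R$, this class is the intersection number with $H$. It
is $\pm1$ on the small meridians of $\partial H$, so it is nonzero on every
component of $\partial_+B_1$.

The ribbon crosses each attaching torus $S^1\times S^{j-1}$ exactly along
$\{*\}\times S^{j-1}$, and positively. So $\lambda$ restricts to the class of
$d\theta$ on each attaching region. By the Mayer--Vietoris sequence,
$\lambda|_{\partial_+B_1}$ extends to a class on $B_2$ with value $1$ on every
core. Thus $B_2$ is a layer.
\end{proof}

\subsection{Third step: pairing the handles.}\label{pairing}

The next lemma is Asimov's fusion of two independent handles into a round
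one \cite{As}. We give the proof because we need to see the neck.

\begin{lem}\label{fusion}
Let $W$ be obtained from $L\times[0,1]$ by attaching disjoint ordinary
handles to $L\times1$. Assume that they are grouped into pairs $(g,h)$ of
indices $(j,j+1)$, where $1\le j\le n-3$ may depend on the pair, and that
in each pair:
\begin{enumerate}
\item $j=1$, or $g$ is trivial;
\item $h$ is attached to a component of $L$ that meets $g$.
\end{enumerate}
Then $W$ is diffeomorphic, relative to $L\times 0$, to an elementary
cobordism having a neck, with one round handle of index $j$ for each pair.
\end{lem}

\begin{proof}
Fix a pair. Take a tubular neighborhood $S^{j-1}\times O$ of the attaching
sphere of $g$, compatible with its framing and disjoint from the other
attaching regions. Here $O$ is the open ball of radius $2$ in $\R^{n-j}$.
Let $c$ be the unit circle in the plane of the first two coordinates. Let
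$c\times D^{n-j-1}$ be a thin tubular neighborhood of $c$ in $O$, framed by
the radial direction and the remaining coordinates. Consider the round
handle $c\times D^j\times D^{n-j-1}$ attached along the torus
$T_0=c\times S^{j-1}$.

Cut $c$ into the half circles $c_-$ and $c_+$ according to the sign of the
first coordinate. The part of the round handle over $c_-$ is a $j$-handle
attached along $S^{j-1}\times\beta$, where $\beta$ is the ball
$c_-\times D^{n-j-1}$. After an isotopy, it is $g$. The part over $c_+$ is a
$(j+1)$-handle $h_0$, attached after $g$ along the sphere
\[
S_0=(S^{j-1}\times c_+)\cup(D^j\times\partial c_+).
\]
Let $\delta$ be the part of the planar disk bounded by $c$ that lies
outside $\beta$. It is a disk bounded by $c_+$ and by an arc
$J\subset\partial\beta$. In the level above $g$, the sphere $S_0$ bounds the
ball
\[
E=(S^{j-1}\times\delta)\cup(D^j\times J)\cong D^j\times c_+ .
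\]
The framing of $S_0$ consists of its normal in $E$ and of the last $n-j-2$
coordinate vectors, which frame $E$. So $S_0$ is a standard framed unknot.

Join a point of $S^{j-1}\times\Int c_+$ to the attaching sphere $S_h$ of $h$
by an arc in $L$ whose interior avoids $E$, the attaching region of $g$, and
all attaching spheres. This is possible by (2), since these spheres have
codimension at least $2$. Form the framed connected sum $S_0\#S_h$ along
this arc, as in a handle slide. Shrinking $E$ gives a framed isotopy from
$S_0\#S_h$ to $S_h$. So we may assume that $h$ is attached along $S_0\#S_h$.

The attaching map of $h$ now differs from that of $h_0$ only over a small
disk in $S^{j-1}\times\Int c_+$, where it still takes values in $L$. Hence
$g\cup h$ is a round handle, with attaching torus $T_0\#S_h$. We do this for
all pairs at once, with disjoint arcs.

It remains to find the neck. If $j=1$, take two small disks transverse to
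the two attaching circles at the points of $\{*\}\times S^0$. If $j\ge2$,
then $g$ is trivial, and in its chart
\[
T_0=\{(|x|-2)^2+y_1^2=1,\quad y_2=\dots=y_{n-1-j}=0\}.
\]
Let the arc start from a point where $|x|=3$, and keep all arcs outside the
open ball of radius $3$ of this chart. The $(n-2)$-disk
\[
\{y_1=0,\quad |x|^2+|y|^2\le4\}
\]
meets $T_0\#S_h$ transversely, exactly in the connected sphere
$\{|x|=1,\ y=0\}$. This is the sphere $\{*\}\times S^{j-1}$ over the midpoint
of $c_-$. The disk meets no other attaching torus.
\end{proof}

\begin{pro}\label{stack}
Let $W$ be a connected cobordism with $\partial_-W$ and $\partial_+W$
nonempty. Assume that $\chi(W,\partial_-W)=0$ and that every component of
$\partial W$ has $H^1\neq0$. Then $W$ is a stack of at most $3n+3$ layers.
Moreover:
\begin{enumerate}
\item if $\partial_-W$ and $\partial_+W$ are connected, so is every
interface between consecutive layers;
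\item there is a connected interface $L$ such that $\pi_1L\to\pi_1W$ is
onto, and which carries a class $\mu\in H^1(L)$ and a loop $w$, contractible
in $W$, with $\mu(w)=1$.
\end{enumerate}
\end{pro}

\begin{proof}
Choose a handle decomposition of $(W,\partial_-W)$, ordered by index, without
handles of index $0$ or $n$ \cite[\S4 and \S8]{Mi}. Let $m_k$ be the number
of $k$-handles. We call these the \emph{old} handles. Write $W=X\cup_LZ$,
where $X$ contains those of index at most $n-2$. We regard $Z$ upside down,
as a collar of $\partial_+W$ with $m_{n-1}$ handles of index $1$.

For $1\le j\le n-2$, the sphere splits as
\[
S^n=(S^j\times D^{n-j})\cup(D^{j+1}\times S^{n-1-j}).
\]
Taking the connected sum with this splitting at a point of $L$ does not
change $W$. It adds a trivial $j$-handle to $X$ and a trivial
$(n-1-j)$-handle to $Z$. We call this a \emph{$j$-stabilization}. After any
number of stabilizations, $W$ is obtained from a collar of $L$ by attaching
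handles of index at least $2$ on both sides. So $L$ is connected and
$\pi_1L\to\pi_1W$ is onto.

Every component of $\partial_-W$ contains a small ball away from which all
the old handles of $X$ are attached. As $L$ is connected, the new boundary
summands of $X$ can be moved into any of these balls. So each trivial handle
may be attached at any stage and on any component. The same holds for $Z$.

\smallskip
\emph{Counting.}
We want to group the handles of $X$, and those of $Z$, into pairs of three
types:
\begin{itemize}
\item an old $1$-handle and a trivial $2$-handle;
\item a trivial $(k-1)$-handle and an old $k$-handle, $2\le k\le n-2$;
\item two trivial handles of consecutive indices.
\end{itemize}
Record a $j$-stabilization by the monomial $t^j$. The old handles of $X$
need the partners
\[
A_X=m_1t^2+\sum_{k=2}^{n-2}m_kt^{k-1},
\]
and those of $Z$ need $A_Z=m_{n-1}t^{n-3}$. On either side, a pair of the
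third type uses $(1+t)t^j$ for some $1\le j\le n-3$. So we must solve
\begin{equation}\label{count}
A_X+(1+t)P=A_Z+(1+t)Q,
\end{equation}
where $P$ and $Q$ are combinations of $t,\dots,t^{n-3}$ with nonnegative
integer coefficients. The polynomial $A_X-A_Z$ involves only
$t,\dots,t^{n-2}$, and its value at $t=-1$ is
\[
\sum_{k=1}^{n-1}(-1)^{k-1}m_k=-\chi(W,\partial_-W)=0 .
\]
Hence it is $(1+t)$ times an integer combination of $t,\dots,t^{n-3}$. So
\eqref{count} has solutions in which all coefficients of $P$ and $Q$ exceed
the number of components of $\partial W$. Fix one, and perform the
stabilizations recorded by either side of \eqref{count}.

\smallskip
\emph{Attaching the pairs.}
We build $X$ in stages numbered $0,\dots,n-2$. At stage $0$, attach all pairs
of the third type, with at least one pair of indices $(1,2)$ on each
component of $\partial_-W$. At stage $k\ge1$, attach all the old $k$-handles
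together with their partners. Each partner is placed on a component met by
its old handle. Empty stages are omitted. By Lemma \ref{fusion}, each stage
is an elementary cobordism with a neck.

We check the other hypothesis of Proposition \ref{three}. For stage $0$,
choose a class that is nonzero on every component of $\partial_-W$. It
extends over the trivial handles. For the later stages, let $\mu\in H^1(X)$
be dual to the union of the cocores of the trivial $1$-handles of stage $0$.
It is defined on all of $X$, because no other handle runs over these. Above
stage $0$, every component of a level between two stages contains the
summand $S^1\times S^{n-2}$ created by one of these handles. Indeed, handles
of index between $1$ and $n-2$ neither create nor split components. So $\mu$
is nonzero on each such component.

Thus each stage is a stack of three layers. The same applies to $Z$, which
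has only the stages $0$ and $1$, and a layer turned upside down is a layer.
There are at most $(n-1)+2$ stages, hence at most $3n+3$ layers.

Assertion (1) follows from Proposition \ref{three}. For (2), restrict $\mu$
to $L$, and let $w$ run once over one of the trivial $1$-handles of stage
$0$. It is contractible in $W$, since a stabilization takes place in a ball.
\end{proof}

Now let $M$ be closed and connected, with $\chi(M)=0$. Remove the interiors
of two disjoint copies of $S^1\times D^{n-1}$. What remains is a cobordism
from $S^1\times S^{n-2}$ to $S^1\times S^{n-2}$, to which Proposition
\ref{stack} applies. Putting the two solid tori back, we find that $M$ is a
stack of at most $3n+5$ layers with connected interfaces. By Proposition
\ref{foliate}, it has a foliation of depth one.

\section{Adjusting the homotopy class of the hyperplane field.}
\label{homotopy}

Let $\omega'$ be a nonsingular $1$-form on the closed connected manifold $M$.
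Then $\chi(M)=0$, so $M$ is a stack of layers as above. We shall reach the
class of $\omega'$ by inserting four more layers and choosing the signs of
their cohomology classes.

We use the following standard facts of obstruction theory. Two nonsingular
forms $\omega_0,\omega_1$ have a primary difference
$d(\omega_0,\omega_1)\in H_1(M)$. It is additive, and is represented by the
suitably oriented curve along which the forms are negatively proportional,
when this curve is cut out transversely. If it vanishes, $\omega_1$ is
homotopic to a form equal to $\omega_0$ outside any given ball. Inside the
ball, the two then differ by an element of $\pi_n(S^{n-1})=\Z/2$.

Consider the function $\Phi$ of a stack of elementary cobordisms, and an
orientation $o$ of all the cores. Let $\alpha$ be a $1$-form that is positive
on the oriented cores. Near a core, $d\Phi(\partial_\theta)=0$ and
$\alpha(\partial_\theta)\ne0$. So $d\Phi+\epsilon\alpha$ is nonsingular for
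small $\epsilon>0$. The possible $\alpha$ form a convex set, so the homotopy
class of this form depends only on $\Phi$ and $o$. We write it $[\Phi,o]$.

The form \eqref{form} stays nonsingular when $b$ is multiplied by a positive
constant. It therefore represents $[\Phi,o]$, where each core is oriented so
that the class $\xi$ of its layer is positive on it. Changing $\xi$ to $-\xi$
in one layer reverses the cores of that layer and no others.

\begin{lem}\label{reverse}
Let $\bar o$ be obtained from $o$ by reversing one core $c$ of index $1$.
\begin{enumerate}
\item The primary difference of $[\Phi,o]$ and $[\Phi,\bar o]$ is $e[c]$,
where $c$ is oriented by $o$, and the sign $e=\pm1$ depends only on $n$ and
on conventions.
\item If $c$ is contractible in $M$, these classes have representatives that
agree outside a ball and differ inside it by the nonzero element of
$\pi_n(S^{n-1})$.
\end{enumerate}
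\end{lem}

\begin{proof}
We can choose representatives $\omega_+,\omega_-$ that agree outside a thin
tube around $c$, and inside it are
\[
\omega_\pm=d\Phi\pm\epsilon\rho\,d\theta .
\]
Here $\rho$ is a cut-off function equal to $1$ near $c$. These forms are
negatively proportional exactly along $c$. Modulo $\omega_+$, the form
$\omega_-$ equals $2\,d\Phi$, whose derivative normal to $c$ is twice the
Hessian of $\Phi$. This is nondegenerate, with negative determinant. That
proves (1).

If $c$ is contractible, its handle is untwisted. Since $n\ge4$, it is an
unknotted circle in a ball, which we may assume to contain the tube. Choose
a coframe on this ball whose first covector is $\omega_+$. Then $\omega_-$
defines a map $(D^n,\partial D^n)\to(S^{n-1},*)$. Its Pontryagin manifold is
$c$, framed by the other covectors of the coframe composed with the Hessian.
The Hessian is constant in the coordinates of the handle, so it does not
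affect the class of the framing in $\pi_1SO(n-1)=\Z/2$. Along $c$, the form
$\omega_+$ is dual to the tangent direction. Consequently the tangent vector
and the normal framing of $c$ together form a null-homotopic loop of frames
of the ball. For the framing that extends over a spanning disk, this loop is
a full rotation, which is not null-homotopic. So our framing is the other
one, and it represents the nonzero element.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $L,\mu,w$ be given by Proposition \ref{stack}(2). Putting back the solid
tori adds no generators to the fundamental group, so $H_1(L)\to H_1(M)$ is
onto. Thicken $L$ to a product $L\times[0,4]$ in the stack. Let $\Phi_0$ be the
resulting function, which has no critical point in this product, and let
$o_0$ be the orientation of the cores. Let $a\in H_1(M)$ be the primary
difference of $[\Phi_0,o_0]$ and $\omega'$.

Choose an embedded oriented loop $c\subset L$ representing $ea$. By adding
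copies of $w$, we arrange that $\mu(c)>0$. We also take $w$ embedded.

A tubular neighborhood of $c$ in $L$ is the mapping torus of the identity or
of a reflection of $D^{n-2}$. On $D^{n-2}\times[0,2]$, take the standard
function that equals the second projection near the boundary and has a
cancelling pair of critical points, of indices $1$ and $2$, with values
$\frac12$ and $\frac32$. It is modelled on
\[
z^3-z-x_1^2+x_2^2+\dots+x_{n-2}^2,
\]
and can be taken invariant under the reflection of $x_{n-2}$. Use it in each
fiber of the mapping torus to modify $\Phi_0$ in $L\times[0,2]$. Do the same
along $w$ in $L\times[2,4]$. Call the new function $\Phi_1$.

It cuts $L\times[0,4]$ into four elementary cobordisms, with one core each,
and with connected interfaces. The first two cores are parallel to $c$, and
the last two to $w$. The pull-back of $\mu$ makes all four into layers. Let
$o_1$ be the resulting orientation of the cores of $\Phi_1$.

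We have $[\Phi_1,o_1]=[\Phi_0,o_0]$. Indeed, the two functions agree outside
two disjoint tubes, and in these tubes both are annihilated by the field
$\partial_\theta$ that runs along $c$ or $w$. Choose $\alpha$ positive on this
field and on the old cores. Then
\[
(1-s)\,d\Phi_0+s\,d\Phi_1+\epsilon\alpha,\qquad 0\le s\le1,
\]
is a path of nonsingular forms for small $\epsilon$.

Change the sign of the class on the first new layer. By Lemma
\ref{reverse}(1), the primary difference with $\omega'$ becomes zero. By Lemma
\ref{reverse}(2), one of the two choices of sign on the third new layer then
gives the homotopy class of $\omega'$. The stack has at most $3n+9$ layers and
its interfaces are connected. So the foliation of Proposition \ref{foliate}
has at most $3n+8$ compact leaves.
\end{proof}

\section{Inducing the foliation from a fixed one.}\label{universal}

Let $Y$ be the connected sum of two solid tori $D^2\times S^1$, regarded as a
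cobordism between two $2$-tori. It has a Morse function $\psi:Y\to[0,1]$ with
a critical point of index $2$ at level $\frac14$ and one of index $1$ at level
$\frac34$. The levels in between are spheres. Fix collars of the boundary
tori, with coordinates $(\sigma,\tau,\psi)$, where the $\sigma$-circles are
the meridians.

Let $U$ be obtained from $S^1\times Y$ by gluing its two boundary components
by
\[
(\theta,\sigma,\tau)\longmapsto(\sigma,\theta,\tau).
\]
The form
\[
\Omega=d\psi+b(\psi)\,d\theta
\]
is nonsingular, integrable, and smooth on $U$. It defines the foliation $\U$.
The gluing locus is a compact leaf, a $3$-torus. The other leaves are the
fibers of $\theta+G(\psi)$, and each is diffeomorphic to $\Int Y$.

There is a smooth map $\Gamma:S^1\times[0,1]\to Y$ such that:
\begin{itemize}
\item $\psi(\Gamma(v,s))=s$;
\item $\Gamma(v,s)=(v,0,s)$ for $s$ near $0$ and near $1$;
\item $\Gamma(v,s)$ does not depend on $v$ for $s$ near $\frac12$.
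\end{itemize}
To get it, carry a meridian of the lower torus upwards, past the first
critical level and avoiding the critical point. It is now a loop in a
sphere, and can be contracted as it continues to rise. Do the same downwards
from the upper torus, and join the two resulting points by a path on which
$\psi$ is the parameter.

\begin{proof}[Proof of Theorem B]
By Section \ref{homotopy}, the given field is homotopic to a foliation
defined on each layer $B_i$ of a stack by $\omega=d\phi_i+b(\phi_i)\,du_i$.
The set $\{\phi_i<\frac12\}$ is a collar of $\partial_-B_i$. On it, let $v_i$
be the extension of $u_{i-1}|_{\partial_-B_i}$ that is constant along
$\nabla$. On $\{\phi_i>\frac12\}$, define $v_i$ in the same way from
$u_{i+1}$. For the first and the last layer, one of these two sets is empty.
Put
\[
F_i=\bigl(u_i,\Gamma(v_i,\phi_i)\bigr):B_i\to S^1\times Y .
\]
By the third property of $\Gamma$, this is well defined and smooth across the
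critical level.

Near the interface of $B_i$ and $B_{i+1}$, the coordinates
$(\theta,\sigma,\tau)$ of $F_i$ are $(u_i,u_{i+1},0)$, and those of $F_{i+1}$
are $(u_{i+1},u_i,0)$. These correspond under the gluing. So the $F_i$ fit
together into a smooth map $F:M\to U$. By construction $F^*\Omega=\omega$.
Since $\omega$ is nonsingular, $F$ is transverse to $\U$ and induces our
foliation.
\end{proof}

We do not know whether $(U,\U)$ can be replaced by the Reeb foliation of
$S^3$, nor whether the number of compact leaves in Theorem A can be bounded
independently of the dimension.

\section{Manifolds with boundary.}\label{boundary}

The construction also gives foliations having prescribed boundary leaves.

\begin{TAP}
Let $M$ be a compact connected manifold of dimension at least $4$, each of
whose boundary components has a positive first Betti number. Then every
co-oriented hyperplane field tangent to $\partial M$ is homotopic, among such
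fields, to a smooth foliation of depth one.
\end{TAP}

The hypothesis on the boundary is necessary. By Thurston's stability theorem
\cite{Th74}, if a co-oriented smooth foliation of codimension one on a compact
connected manifold is tangent to the boundary and has a compact leaf with
zero first Betti number, then all its leaves are compact.

\begin{proof}
Let $\partial_-M$ and $\partial_+M$ be the parts of the boundary where the
co-orientation points inwards and outwards. By the Poincar\'e--Hopf theorem,
$\chi(M,\partial_-M)=0$. For each of these two parts that is empty, remove a
solid torus from $M$, as at the end of Section \ref{build}. Proposition
\ref{stack} applies to the remaining cobordism, so $M$ is a stack of layers.

The argument of Section \ref{homotopy} now goes through with the forms
$\alpha$ vanishing along $\partial M$ and all homotopies relative to
$\partial M$. The primary difference lies in the $(n-1)$-st cohomology group of
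$(M,\partial M)$ with coefficients in the orientation system. By Lefschetz
duality this is again $H_1(M)$, and the secondary difference is again
supported in a ball. Proposition \ref{foliate} gives the foliation.
\end{proof}

\end{document}
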